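\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\newtheorem{coroalph}[theoalph]{Corollary}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand\C{\mathbb{C}}
\newcommand\CC{\overline{\C}}
\newcommand\PP{\mathbf{P}}
\newcommand\EE{\mathbf{E}}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\CE}{CE}

\begin{document}

\title[Most rational maps are Collet-Eckmann]{Most rational maps of high degree are Collet-Eckmann.}
\author{Claude}
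\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random rational map of degree~$d$, distributed according to the Fubini-Study volume, satisfies the Collet-Eckmann condition and has the whole sphere as its Julia set with probability $1 - O(1/d)$.
Thus most rational maps of high degree have an exponentially mixing invariant measure equivalent to area, and hyperbolic maps occupy a vanishing proportion of the parameter space.

The order $1/d$ is sharp.
The exceptional probability is at most $(8\Area(M)/\pi + o(1))/d$, where~$M$ is the Mandelbrot set, and at least the same expression with~$M$ replaced by the union of its hyperbolic components.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the dynamics of a rational map $f : \CC \to \CC$ chosen at random.
Two kinds of behavior are known to occur with positive probability in the space~$\Rat_d$ of maps of degree $d \ge 2$.
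A hyperbolic map is regular: almost every orbit converges to an attracting cycle.
A Collet-Eckmann map whose Julia set is~$\CC$ is stochastic: almost every orbit is equidistributed with respect to an absolutely continuous measure.
We determine which kind prevails when the degree is large.

\subsection{The Collet-Eckmann condition.}
Denote by~$\CE_d$ the set of those $f \in \Rat_d$ such that every critical value~$v$ of~$f$ satisfies
$$
\liminf_{n \to \infty} \tfrac{1}{n} \log |(f^n)'(v)| > 0.
$$
Such a map has no attracting or parabolic cycle.
By~\cite{GS} it has no rotation domain or Cremer point either, so its Julia set is~$\CC$.
It satisfies the Topological Collet-Eckmann condition, see~\cite{PRS}.
For maps satisfying the latter condition, Przytycki and Rivera-Letelier constructed an absolutely continuous invariant measure and established its statistical properties~\cite{PR}.

It is natural to ask how much of~$\Rat_d$ their theory describes.
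Rees proved that maps with an absolutely continuous invariant measure form a set of positive volume~\cite{Re}, and Aspenberg proved the same for~$\CE_d$~\cite{Asp}; see also~\cite{AGMV}.
These results are obtained by perturbing special maps, and they give no estimate of the proportion of~$\Rat_d$ involved.
The conjecture of Palis~\cite{Pa}, proved for real quadratic polynomials in~\cite{Ly, AM}, suggests that almost every rational map is regular or stochastic.
Fatou's conjecture predicts that hyperbolic maps form an open and dense set.

\subsection{The proportion of Collet-Eckmann maps.}
The space~$\Rat_d$ is the complement of a hypersurface in a projective space of dimension $2d + 1$.
Up to a factor, this projective space has exactly one Fubini-Study metric that is invariant under composition on both sides with rotations of~$\CC$.
Let~$\nu_d$ be its normalized volume.
Concretely, $\nu_d$ is the law of
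$$
f(z) = \frac{\sum_{j = 0}^d \binom{d}{j}^{1/2} p_j z^j}{\sum_{j = 0}^d \binom{d}{j}^{1/2} q_j z^j},
$$
where the $p_j$ and $q_j$ are independent standard complex Gaussian variables.

Let~$M$ be the Mandelbrot set of the family $\zeta \mapsto \zeta^2 + \kappa$, and let $H \subset M$ be the set of parameters~$\kappa$ for which there is an attracting cycle in~$\C$.

\begin{theoalph}\label{t:main}
As $d \to \infty$ we have
\begin{multline*}
\frac{8 \Area(H) + o(1)}{\pi d}
\le
\nu_d \{ f \mid f \text{ has an attracting cycle} \}
\\ \le
1 - \nu_d(\CE_d)
\le
\frac{8 \Area(M) + o(1)}{\pi d}.
\end{multline*}
In particular $\nu_d(\CE_d) \to 1$.
\end{theoalph}

The main cardioid alone contributes $3/d$ to the lower bound.
The two constants coincide if and only if $M \setminus H$ has zero area, which is conjectured but not known.
The theorem does not settle the conjecture of Palis in any fixed degree.
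It proves it outside a set of measure $O(1/d)$, and it shows that hyperbolic maps, whether dense or not, have measure $O(1/d)$.

\subsection{Statistical properties.}
Combining Theorem~\ref{t:main} with Theorems~B and~C of~\cite{PR} gives the following.

\begin{coroalph}
Outside a subset of~$\Rat_d$ of measure $O(1/d)$, every map has a unique invariant probability measure that is absolutely continuous with respect to area.
This measure has a density bounded away from zero, it is exponentially mixing, and it satisfies the Central Limit Theorem for Lipschitz observables.
\end{coroalph}

\subsection{Strategy.}
A random map has derivative of order~$\sqrt{d}$ at most points, and its values at points much farther apart than~$d^{-1/2}$ are nearly independent.
This independence controls only a finite piece of an orbit.
Moreover there are $2d - 2$ critical orbits, so events of probability~$1/d$ do happen to some of them.
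For example, we cannot ask that the map be expanding at every critical value.

The proof has a probabilistic part and a dynamical part.
After preparing the Gaussian estimates in~\S\ref{s:preliminaries}, we follow in~\S\ref{s:first} the orbit of a random critical point for~$N$ steps.
We show that it has at most~$m$ close encounters with itself or with the critical set, where~$m$ does not depend on~$N$.
There is one exception that is not negligible: the critical point can be almost fixed.
The map is then locally close to a quadratic polynomial, and we discard it when the parameter of this polynomial is close to~$M$.

In~\S\ref{s:expansion} we deduce that the remaining maps are expanding away from their critical points, with constants polynomial in~$d$.
In~\S\ref{s:exclusion} we use a parameter exclusion to show that all but a negligible set of them belong to~$\CE_d$.
Theorem~\ref{t:main} is proved in~\S\ref{s:proof}.

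\subsection{Notes and references.}
Parameter exclusion goes back to Jakobson~\cite{J}.
Bound periods and essential returns are due to Benedicks and Carleson~\cite{BC}, and our use of distortion sums and nested parameter disks follows Tsujii~\cite{Ts} and Gao and Shen~\cite{GaS}.
Lemma~\ref{l:entry} uses the shrinking neighborhoods of Przytycki~\cite{P}.
The closest results we know concern circle maps with a fixed number of critical points and a large amplitude~\cite{WY, Ta}.
The Gaussian model is that of Kostlan, Shub and Smale, see~\cite{EK, SS}.
For the appearance of~$M$ in general families see~\cite{DH, McM}.

\section{Preliminaries.}\label{s:preliminaries}

\subsection{Conventions.}
Derivatives are measured in the metric $|dz|/(1 + |z|^2)$, for which~$\CC$ has area~$\pi$.
Distances are the corresponding chordal distances, so $\diam \CC = 1$.
We write $\Crit$ for the critical set of~$f$, and
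$$
\delta(x) = \dist(x, \Crit).
$$
A \emph{pull-back} of a set by~$f^n$ is a connected component of its preimage.
Put
$$
\ell = d^{-1/2}, \quad \beta = 10^{-3}, \quad \rho_1 = \ell d^{-\beta}, \quad \rho_2 = \ell d^{-2\beta}.
$$
Constants never depend on~$d$, and~$d$ is always large in terms of them.
The letter~$C$ denotes a constant that can change from line to line.
We write $X \lesssim Y$ for $X \le d^{o(1)} Y$.
An event is \emph{negligible} if its probability is $o(1/d)$.

\subsection{The Gaussian model.}
Let~$V_d$ be the space of homogeneous polynomials of degree~$d$ on~$\C^2$, with the unitarily invariant Hermitian product for which the monomials $\binom{d}{j}^{1/2} X^j Y^{d - j}$ are orthonormal.
Let $F = (p, q)$ be a standard Gaussian vector of~$V_d^2$, and $f = p/q$.
For $x \in \CC$, let $\| F(x) \|$ be the norm of the value of~$F$ at a unit vector representing~$x$.

A \emph{chart at~$x$} is the coordinate $u = z/\ell$, after a rotation taking~$x$ to~$0$.
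In it
$$
p = \sum b_j p_j u^j, \quad q = \sum b_j q_j u^j, \quad b_j = \tbinom{d}{j}^{1/2} \ell^j.
$$
Here $b_0 = b_1 = 1$, $b_2^2 = (d - 1)/2d$, and $b_j^2 \ge 1/(2 \, j!)$ for $j \le \log d$.
The chart is \emph{adapted} if in addition we compose~$F$ with a unitary map so that $p_0 = 0$ and $q_0 = \| F(x) \|$.
For a fixed~$x$, the variable~$q_0^2$ then has density $t e^{-t}$, and the $p_j, q_j$ with $j \ge 1$ are independent standard Gaussian variables.
The critical points are the zeros of $W = p_u q - p q_u$.
We write $|W(x)|$ and $|W_u(x)|$ for the values at the center of a chart at~$x$.
In an adapted chart,
\begin{equation}\label{e:W}
|W(x)| = q_0 |p_1|, \quad |W_u(x)| = 2 b_2 q_0 |p_2|, \quad |f'(x)| = |W(x)| / (\ell q_0^2).
\end{equation}

\begin{lemm}\label{l:regular}
There is an absolute constant $C_1 \ge 1$ such that, with $L_0 = d^{C_1}$, the following properties hold outside a negligible event.
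\begin{enumerate}
\item[(R1)]
$\| F(x) \| \le \log d$ for every~$x$.
\item[(R2)]
The critical points are simple and at least $1/L_0$ apart, and $\delta(x)/L_0 \le |f'(x)| \le L_0 \delta(x)$ for every~$x$.
If $c \in \Crit$ and $\dist(x, c) \le 1/L_0$, then $\dist(f(x), f(c)) \ge \dist(x, c)^2 / L_0$.
\item[(R3)]
For parameters within $1/L_0$ of~$F$, the first and second derivatives of~$f(x)$ with respect to~$x$ and to the parameter are bounded by~$L_0$.
The critical points move holomorphically, with speed at most~$L_0$.
\item[(R4)]
Every pull-back by~$f$ of a ball of radius~$\rho_1$ has diameter at most~$\rho_2$, and~$f$ has degree at most~$200$ on it.
\end{enumerate}
Property \emph{(R1)} fails with probability $O(d^{-10})$.
\end{lemm}

We call~$F$ \emph{regular} if it has these properties.
Increasing~$C_1$ if necessary, for a regular~$F$ and $e = \dist(x, y)$ we have
\begin{equation}\label{e:distortion}
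\dist(f(x), f(y)) \le |f'(x)| \, e \left( 1 + \frac{L_0^2 e}{\delta(x)} \right),
\qquad
\left| \frac{|f'(y)|}{|f'(x)|} - 1 \right| \le \frac{L_0^2 e}{\delta(x)}.
\end{equation}

\begin{proof}
\partn{1}
Outside an exponentially unlikely event the norm of~$F$ in~$V_d^2$ is at most~$d$, so~$F$ is $d^2$-Lipschitz on the unit sphere.
A union bound over a net gives~(R1).
Under~(R1) the functions~$p$ and~$q$ are bounded by $8 \log d$ on $\{ |u| \le 2 \}$ in every chart, so their derivatives of bounded order are $\lesssim 1$ on $\{ |u| \le 1 \}$.

\partn{2}
Take a net of mesh $\ell d^{-2}$, with $O(d^5)$ points.
At a given point, the event $\| F \| \lesssim d^{-2}$ has probability $\lesssim d^{-8}$.
By~\eqref{e:W}, so does the event that $\| F \| \ge d^{-2}$ and $|W|, |W_u| \lesssim d^{-2}$.
Hence we can assume that everywhere
$$
\| F \| \ge d^{-2} \quad \text{and} \quad \max \{ |W|, |W_u| \} \ge d^{-2}.
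$$
Cauchy's estimates and the inverse function theorem, applied to~$W$, give~(R2) and~(R3).

\partn{3}
In the same way, a net of mesh $\ell d^{-3}$ shows that outside an event of probability $O(d^7 d^{-10})$, in every adapted chart
$$
\max_{1 \le j \le 100} |p_j| \ge d^{-1/20}.
$$
Put $s = d^{-2\beta}/2$.
It follows that $\sup_{|u| \le s} |p| \gtrsim d^{-1/4}$.

On this disk~$p$ is within $\lesssim d^{-2}$ of its Taylor polynomial of degree~$1/\beta$.
A connected set joining~$0$ to $\{ |u| = s \}$ has a point at distance at least $s/C$ from all the roots of that polynomial.
At such a point $|p| \gtrsim d^{-1/4}$.
On the other hand, if the chart is centered at a point of a pull-back as in~(R4), then $|p| \lesssim \ell$ on the part of the pull-back in $\{ |u| \le s \}$.
This proves the bound on the diameter.
If~$p$ had~$200$ zeros in $\{ |u| \le s \}$, dividing by the corresponding Blaschke product would give $\sup_{|u| \le s} |p| \lesssim d^{-2/5}$.
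This proves the bound on the degree.
\end{proof}

From now on, upper bounds for probabilities refer to the intersection of the event in question with~(R1).

\subsection{Conditioning.}
To \emph{observe~$F$} on a list~$Z$ of points, with repetitions, is to condition on the jets of~$F$ of the corresponding orders.
The conditional law is a translate of the standard Gaussian law on the space of pairs of polynomials vanishing on~$Z$.
This remains true if each point of the list is chosen in terms of the previous observations.
For $x \in \CC$ put
$$
\Pi(x) = \prod_{z \in Z} \min \{ 1, \dist(x, z)/\ell \}.
$$

\begin{lemm}\label{l:conditioning}
Suppose~$Z$ has $O(\log \log d)$ elements and $x \notin Z$.
Then there is a unit vector $h \in V_d$ that vanishes on~$Z$ and has modulus $\gtrsim \Pi(x)$ at~$x$.
Given the observations on~$Z$, for every $y \in \CC$ and $\rho > 0$ we have
\begin{equation}\label{e:conditioning}
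\PP \{ \dist(f(x), y) \le \rho \} \lesssim \frac{\rho^2}{\Pi(x)^2},
\qquad
\PP \{ |W(x)| \le \rho \} \lesssim \frac{\rho^2}{\Pi(x)^4}.
\end{equation}
If~$F(x)$ is also given, the second probability is $\lesssim \rho^2 / (\Pi(x) \| F(x) \|)^2$.
\end{lemm}

\begin{proof}
Let $u_1, \ldots, u_n$ be the points of~$Z$ in a chart at~$x$, and put $h_0(u) = \prod (1 - u/u_j)$.
Both~$h_0$ and~$u h_0$ vanish on~$Z$, and their norms in~$V_d$ are at most $C 2^n (n + 1)!^{1/2} / \Pi(x) \lesssim 1/\Pi(x)$.
So the conditional variance of each component of~$F(x)$ is $\gtrsim \Pi(x)^2$.
The same holds for $(p_1, q_1)$ when~$F(x)$ is given too.

If $\dist(f(x), y) \le \rho$, then a fixed unit linear combination of the components of~$F(x)$ has modulus at most $\rho \log d$.
This gives the first estimate.
The last assertion follows from~\eqref{e:W}, and we obtain the second estimate by integrating it over~$F(x)$.
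\end{proof}

We will often use that, under~(R1),
\begin{equation}\label{e:near critical}
|W(x)| \lesssim \delta(x)/\ell.
\end{equation}

\subsection{A random critical point.}\label{ss:palm}
Choose~$F$ at random, then choose one of its $2d - 2$ critical points~$c$ uniformly, and conjugate by a random rotation taking~$c$ to~$0$.
Denote the resulting law by~$\PP^*$.
If a property of~$c$ has $\PP^*$-probability $o(\ell^4)$, then the event that some critical point has it is negligible.

\begin{lemm}\label{l:palm}
Under~$\PP^*$ we have $f = g \circ (p/q)$, where~$g$ is a uniformly distributed rotation and $p_0 = p_1 = 0$.
The rotation~$g$ and the other coefficients are independent.
The variable~$q_0^2$ has density~$t e^{-t}$, the law of~$p_2$ is the standard Gaussian law weighted by~$|p_2|^2$, and the remaining coefficients are standard Gaussian variables.
\end{lemm}

\begin{proof}
Apply the Kac-Rice formula~\cite[Chapter~6]{AW} to the zeros of~$W$.
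By~\eqref{e:W}, given~$q_0$ the density of~$W(x)$ at~$0$ is $1/(\pi q_0^2)$, and the Jacobian is $4 b_2^2 q_0^2 |p_2|^2$.
Their product is a constant multiple of~$|p_2|^2$.
The assertion about~$g$ follows from the invariance of the model.
\end{proof}

Under~(R1) the weight~$|p_2|^2$ is $\lesssim 1$.
So Lemma~\ref{l:conditioning} can be used for upper bounds on $\PP^*$-probabilities, provided that the list contains~$c$ at least twice.

\section{The first iterates of a critical point.}\label{s:first}
In this section we describe the initial part of each critical orbit.
The result is Proposition~\ref{p:first}, which is stated in~\S\ref{ss:model}.
Its proof is completed in~\S\ref{ss:proof of first}.

\subsection{The quadratic model.}\label{ss:model}
Let~$c$ be a critical point, in the coordinates of Lemma~\ref{l:palm}, and let $z_n = f^n(c)$.
Write $g(w) = (e^{i\theta} w + z_1)/(1 - \bar{z}_1 e^{i\theta} w)$ and put
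$$
a = \frac{|p_2|}{q_0}, \quad
\omega = \frac{\min \{ |p_2|, q_0 \}}{(\log d)^3}, \quad
\Lambda = \frac{e^{i\theta} b_2 p_2 d}{q_0}, \quad
\kappa = \Lambda z_1.
$$
The \emph{core} of~$c$ is the disk $\{ |u| \le \omega \}$.
Under~(R1), on the core we have $p/q = (1 + o(1)) b_2 p_2 u^2/q_0 = o(1)$.
Therefore, if $\dist(z_1, c) \le \ell$, then in the coordinate $\zeta = \Lambda z$ the map~$f$ has the form
\begin{equation}\label{e:model}
\zeta \mapsto \kappa + \zeta^2 (1 + o(1)),
\end{equation}
uniformly on the core.
In this coordinate the radius of the core is comparable to $a \omega/\ell \lesssim 1/\ell$.
We write $\zeta_n = \Lambda z_n$.

By Lemma~\ref{l:palm}, the point~$z_1$ is uniformly distributed and independent of $(p_2, q_0, \theta)$.
So for a Borel set $E \subset \C$,
\begin{equation}\label{e:kappa}
\PP^* ( \kappa \in E \mid p_2, q_0 ) \le \frac{\Area(E)}{\pi |\Lambda|^2},
\qquad
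(2d - 2) \, \EE^* |\Lambda|^{-2} = \frac{8}{d}.
\end{equation}
Both~$|p_2|$ and~$q_0$ have density $2 t^3 e^{-t^2}$.
Thus, for $0 \le s \le 2$ and $0 < r \le 4$,
\begin{equation}\label{e:small core}
\EE^* \left( a^{s - 2} \, \mathbf{1}_{\omega \le r} \right) \lesssim r^{2 + s}.
\end{equation}

Let~$M_\e$ be the $\e$-neighborhood of~$M$.

\begin{prop}\label{p:first}
There are absolute constants $m$, $C_0 \ge 2$ and $\gamma \in (0, \beta/10)$ such that the following holds for all $\e > 0$ and $N \ge 1$.
Outside an event of probability at most $(8 \Area(M_\e) + o(1))/(\pi d)$, the pair~$F$ is regular and each critical point~$c$ is of one of the following types.
\begin{description}
\item[Ordinary]
$\delta(z_n) \ge d^{-C_0}$ for $1 \le n \le N$.
At most~$m$ of these~$n$ satisfy $\delta(z_n) \le 4 \rho_1$, and at most~$m$ satisfy $\dist(z_n, c) \le \ell$.
\item[Special]
$\omega \ge 2 d^{-\gamma}$, $|\kappa| \le d^{\gamma}$ and $\kappa \notin M_\e$.
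There is $k = O(\log \log d)$ such that $z_1, \ldots, z_{k - 1}$ lie in $\{ |u| \le \tfrac{3}{2} d^{-\gamma} \}$ and $\delta(z_n) > 4 \rho_1$ for $k \le n \le k + N$.
For $k < n \le k + N$, the point~$z_n$ is at distance greater than~$\ell$ from $z_0, \ldots, z_{n - 1}$.
\end{description}
\end{prop}

\subsection{Close times.}
The \emph{gap} of a time $n \in \{ 1, \ldots, N \}$ is $\min_{j < n} \dist(z_n, z_j)/\ell$.
The time is \emph{close} if its gap is at most~$1$.

\begin{lemm}\label{l:close}
For each $m_0 \ge 3$ there is a constant~$C'$, independent of~$N$, such that the following assertions hold outside an event of $\PP^*$-probability $o(\ell^4)$.
\begin{enumerate}
\item[1.]
The gaps of the first $m_0 + 2$ close times are at least~$d^{-C'}$.
\item[2.]
Either $z_1, \ldots, z_{m_0}$ belong to the core, or there are at most $m_0 + 1$ close times.
\end{enumerate}
\end{lemm}

\begin{proof}
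Observe~$F$ twice at~$c$, and then successively at $z_1, z_2, \ldots$
By~\eqref{e:conditioning}, given the observations preceding~$z_n$,
\begin{equation}\label{e:next gap}
\PP^* \{ \text{the gap of $n + 1$ is at most } \eta \}
\lesssim
\min \left\{ 1, \left( \ell \eta / \Pi(z_n) \right)^2 \right\}.
\end{equation}
If~$n$ is not close, then $\Pi(z_n) = 1$.
For $n = 0$ the estimate holds with~$\Pi$ replaced by~$1$.
A ball of radius~$\ell/2$ contains at most one of the points~$z_j$ with~$j$ not close, counting~$z_0$ among them.
Hence, if~$n$ is one of the first $m_0 + 2$ close times and has gap~$\eta$, then
\begin{equation}\label{e:crude spread}
\Pi(z_n) \gtrsim \eta^{m_0 + 4}.
\end{equation}
This remains true if~$c$ is observed three times.

\partn{1}
Define $e_0 = 0$ and $e_i = (m_0 + 4) e_{i - 1} + 2$.
By~\eqref{e:next gap}, \eqref{e:crude spread} and induction, we can assume that the gap of the $i$-th close time is at least~$d^{-e_i}$, for $i \le m_0 + 2$.
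This proves assertion~1.

\partn{2}
A \emph{history} specifies the first few close times and, within a factor of~$2$, their gaps $\eta_1, \eta_2, \ldots$, together with the additional data fixed in each case below.
By part~1 there are $\lesssim 1$ histories to consider.
Call a history \emph{costly} if its probability is $\lesssim \ell^4 \eta^{s_0}$, where~$\eta$ is its last gap and $s_0 = 2^{2 - m_0}$.
The probability that a costly history occurs and is followed by another close time is
$$
\lesssim \ell^4 \eta^{s_0} \min \{ 1, \ell^2 \eta^{-2(m_0 + 4)} \} \le \ell^{4 + s_0/(m_0 + 4)}.
$$
So it is enough to show that, unless $z_1, \ldots, z_{m_0}$ are in the core, every history with $m_0 + 1$ close times has a costly initial part.

The first close time contributes a factor $\lesssim (\ell \eta_1)^2$.
If a later close time, with gap~$\eta$, follows a time that is not close, it contributes a factor $\lesssim (\ell \eta)^2$, and the history is costly.
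It remains to treat consecutive close times $n, n + 1, \ldots$, where~$n$ is the first one.

\partn{3}
Suppose $n \ge 2$.
If $\dist(z_n, c) > \ell/2$, then $\Pi(z_n) \gtrsim \eta_1$.
The history up to $n + 1$ has probability $\lesssim (\ell \eta_1)^2 (\ell \eta_2/\eta_1)^2$, and is costly.

So suppose $\dist(z_n, c) \le \ell/2$, in which case $\Pi(z_n) \gtrsim \eta_1^2$.
If $\dist(z_{n + 1}, c) > \ell$, then $\Pi(z_{n + 1}) \gtrsim \eta_2$.
Using $\min \{ 1, t^2 \} \le t$, the history up to $n + 2$ has probability
$$
\lesssim (\ell \eta_1)^2 \cdot \frac{\ell \eta_2}{\eta_1^2} \cdot \frac{\ell \eta_3}{\eta_2} = \ell^4 \eta_3.
$$

Finally suppose $\dist(z_{n + 1}, c) \le \ell$.
At~$z_n$ we have $|p| \lesssim \eta_1^2$ and $|q - q_0| \lesssim \eta_1$.
So either $q_0 \lesssim \eta_1$, or $\dist(z_1, z_{n + 1}) \lesssim \eta_1^2/q_0$ and hence $\dist(z_1, c) \lesssim \ell + \eta_1^2/q_0$.
This is a condition on $(q_0, z_1)$, of probability $\lesssim \ell^2 + \eta_1^4$.
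Therefore the history up to $n + 1$ has probability
$$
\lesssim (\ell^2 + \eta_1^4) (\ell \eta_1)^2 \min \{ 1, (\ell \eta_2/\eta_1^2)^2 \} \lesssim \ell^4 \eta_2.
$$

\partn{4}
Suppose $n = 1$, and let $k \le m_0$ be the first time such that~$z_k$ is outside the core.
By part~2 we can assume that $1, \ldots, k + 1$ are close.
Fix within a factor of~$2$ the value $r \in [d^{-C'}, 2]$ of $\dist(z_k, c)/\ell$.

If $k \ge 2$, we can assume that the radius of the core in the coordinate~$\zeta$ is at least~$100$.
Otherwise $|p_2| \lesssim \ell^{1/2}$ and $|z_1| \le \ell \omega \lesssim \ell^{3/2}$, which has probability $\lesssim \ell^5$.
By~\eqref{e:model}, a point of the core with $|\zeta_j| \ge \max \{ 10, |\kappa| \}$ satisfies $|\zeta_{j + 1}| \ge |\zeta_j|^2/2$.
It follows, also when $k = 1$, that
$$
|\zeta_j| \le |\zeta_k|/2 \ \text{ for } j < k,
\qquad
|\kappa| \le C |\zeta_k|^{s/2}, \ \text{ where } s = 2^{2 - k}.
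$$
We have $|\zeta_k| \le C a r/\ell$ and $\omega \le Cr$.
By~\eqref{e:kappa} and~\eqref{e:small core}, the history up to time~$k$ has probability $\lesssim \ell^{4 - s} r^{2 + 2s}$.

Now observe~$F$ three times at~$c$, so that~$p_2$ is known, and once at each of $z_1, \ldots, z_{k - 1}$.
Then $\Pi(z_k) \gtrsim r^{k + 2}$.
Since $\min \{ 1, t^2 \} \le t^s$ and $sk \le 2$, the history up to $k + 1$ has probability
$$
\lesssim \ell^{4 - s} r^{2 + 2s} \left( \ell \eta_{k + 1}/r^{k + 2} \right)^s
= \ell^4 \eta_{k + 1}^s r^{2 - sk}
\lesssim \ell^4 \eta_{k + 1}^{s_0}.
$$
So it is costly.
\end{proof}

\subsection{Proof of Proposition~\ref{p:first}.}\label{ss:proof of first}
Fix an integer $J \ge 100 C_1$, put $\gamma = \beta/(10(J + 6))$, and choose $m_0 \ge 3$ with $2^{-m_0} \le \gamma/4$.
We assume that~$F$ is regular and that the conclusions of Lemma~\ref{l:close} hold.

\partn{1}
Suppose there are at most $m_0 + 1$ close times.
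This time observe~$F$ twice at each point of the orbit.
By~\eqref{e:conditioning}, at a time that is not close the conditional probability that $|W(z_n)| \lesssim d^{-\beta}$ is $\lesssim d^{-2\beta}$.
So this happens~$2000$ times with probability $\lesssim d^{-4}$.
By~\eqref{e:near critical} we can take $m = m_0 + 2001$.

By assertion~1 of Lemma~\ref{l:close}, we have $\Pi(z_n) \gtrsim d^{-2C'(m_0 + 4)}$ for every $n \le N$.
Thus, if~$C_0$ is large in terms of~$m_0$, then~\eqref{e:conditioning} and~\eqref{e:near critical} show that $\delta(z_n) < d^{-C_0}$ has probability $\lesssim d^{-4}$.
So we can assume that~$c$ is ordinary.

\partn{2}
Suppose $z_1, \ldots, z_{m_0}$ are in the core.
Then $|\zeta_{m_0}| \lesssim 1/\ell$, and~\eqref{e:model} gives $|\kappa| \le d^{\gamma/3}$.
By~\eqref{e:kappa} this event has probability
\begin{equation}\label{e:special}
\lesssim \ell^4 d^{2\gamma/3}.
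\end{equation}
By~\eqref{e:small core} with $s = 0$, the part of it where $\omega < 2 d^{-\gamma}$ has probability $o(\ell^4)$.
So we assume $\omega \ge 2 d^{-\gamma}$, and hence $d^{-\gamma} \lesssim a \lesssim d^\gamma$.

We discard those~$F$ having a critical point with $\kappa \in M_\e$.
By~\eqref{e:kappa} they have probability at most $8 \Area(M_\e)/(\pi d)$.
For $\kappa \notin M_\e$, by~\eqref{e:model} and compactness, $|\zeta_n|$ reaches $\max \{ 10, |\kappa| \}$ in a bounded number of steps.
So the orbit leaves the core after $O(\log \log d)$ steps.

\partn{3}
To study the exit from the core we avoid observing all these points.
Instead observe~$F$ at~$c$ with multiplicity $J + 1$.
Truncate~$p$ and~$q$ at order~$J$, and iterate~$c$ by the resulting map until the first time~$k'$ at which $|\zeta| \ge d^{1/20}$.
The point~$y_{k'}$ so obtained is determined by the observations.
This piece of orbit lies in $\{ |u| \le \ell^{3/4} \}$, where the truncation error is $\lesssim \ell^{J/2}$.
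By~\eqref{e:model} errors are amplified along it by a factor at most~$d$.
So $\dist(y_{k'}, z_{k'}) \le L_0^{-10}$.

Put $y_n = f^{n - k'}(y_{k'})$, and let~$k$ be the first time such that~$y_k$ is outside $\{ |u| \le d^{-\gamma} \}$.
Then $k \le k' + 4$, so $\dist(y_n, z_n) \le L_0^{-4}$ for $k' \le n \le k + 1$.
After observing~$F$ at $y_{k'}, \ldots, y_{k - 1}$ we have $\Pi(y_k) \gtrsim d^{-\gamma(J + 6)} = d^{-\beta/10}$.
By~\eqref{e:conditioning} and~\eqref{e:near critical}, except with conditional probability $\lesssim d^{-\beta}$, we have $\delta(y_k) > 5 \rho_1$ and~$y_{k + 1}$ is at distance greater than~$2\ell$ from~$c$ and from~$y_k$.
In that case $\delta(z_k) > 4 \rho_1$, and~$z_{k + 1}$ is at distance greater than~$\ell$ from $z_0, \ldots, z_k$.

\partn{4}
Finally, start again and observe~$F$ three times at~$c$ and twice at each further point of the true orbit.
If~$z_n$ is at distance greater than~$\ell$ from the previous points, then $\Pi(z_n) = 1$.
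In that case, except with conditional probability $\lesssim d^{-\beta}$, we have $\delta(z_n) > 4 \rho_1$ and~$z_{n + 1}$ is also at distance greater than~$\ell$ from the previous points.
We use this for $O(\log \log d)$ values of~$n$.
By~\eqref{e:special}, the exceptions in parts~3 and~4 have probability $o(\ell^4)$.
Outside them~$c$ is special.
\qed

\section{Expansion away from the critical points.}\label{s:expansion}
Fix $\e > 0$.
The results of this section are deterministic consequences of Proposition~\ref{p:first}.
The main one is the following.

\begin{prop}\label{p:expansion}
For each $K \ge 1$ there are~$B$ and $\la > 1$ such that the following holds when~$F$ satisfies the conclusions of Proposition~\ref{p:first} for a sufficiently large~$N$.
Let $x_0, \ldots, x_{n - 1}$ be an orbit segment on which $\delta \ge d^{-K}$, and let~$s$ be the number of its points where $\delta > 4 \rho_1$.
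Then
$$
|(f^n)'(x_0)| \ge d^{-B + s/B} \la^n.
$$
\end{prop}

\subsection{Special critical points.}
For a special critical point~$c$ put $U_c = B(c, 2\rho_1)$.
By~\eqref{e:model} there is no other critical point in $\{ |u| \le \tfrac{7}{4} d^{-\gamma} \}$.
In particular the sets~$U_c$ are pairwise disjoint.

\begin{lemm}\label{l:special}
There is $\la_0 > 1$, depending only on~$\e$, such that each special critical point~$c$ has the following properties.
\begin{enumerate}
\item[1.]
$\delta(z_n) \ge d^{-2}$ for $1 \le n \le k + N$, and $|(f^{k + 1})'(z_1)| \le L_0^4$.
\item[2.]
If~$z_n$ is the first point of the orbit outside $B(c, \rho_1)$, then it is at distance greater than~$4\rho_1$ from $\Crit \setminus \{ c \}$, and $\delta > 4\rho_1$ at the next~$N$ points.
\item[3.]
If an orbit segment $x_0, \ldots, x_{n - 1}$ lies in $U_c \setminus B(c, \rho)$, then $|(f^n)'(x_0)| \ge C^{-1} \rho \la_0^n$.
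\end{enumerate}
\end{lemm}

\begin{proof}
By Cauchy's estimate, the derivative of~\eqref{e:model} is $2\zeta(1 + o(1))$ on $\{ |u| \le \tfrac{7}{4} d^{-\gamma} \}$.

If $|\kappa| \ge 10$, then a point with $|\zeta| \le 1$ is mapped near~$\kappa$ and then escapes monotonically.
So a segment in~$U_c$ has at most one such point, and at the other points the derivative is at least~$3/2$.

If $|\kappa| \le 10$, then the map is a small perturbation of a member of a compact family of quadratic polynomials, each of which is expanding on its Cantor Julia set.
Apart from a bounded number of steps, a segment in~$U_c$ consists of an initial part near this Cantor set and a final part in $\{ |\zeta| \ge 10 \}$.
It comes near~$0$ at most once, and the orbit of~$\kappa$ is bounded away from~$0$.

As $1 \le |\Lambda| \lesssim d^{1 + \gamma}$, this proves assertion~3 and the first part of assertion~1.
For the second part note that $\prod_{j = 1}^{k - 2} 3|\zeta_j| \lesssim |\zeta_{k - 1}| \lesssim 1/\ell$.
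Assertion~2 holds because a point of the core outside $B(c, \rho_1)$ is mapped outside the core, so~$n$ is $k - 1$ or~$k$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:expansion}.}
A \emph{sojourn} of the segment is a maximal interval of times spent in one of the sets~$U_c$.
A \emph{unit} is either a sojourn or a single time that belongs to no sojourn.
Put $K' = K + C_1 + 1$.
By~(R2) and Lemma~\ref{l:special}, the derivative along a unit of length~$j$ is at least $d^{-K'} \la_0^j$.

We will find~$N_1$, depending only on~$K$, such that every segment with at least~$N_1$ units has an initial block, with at most~$N_1$ units, along which the derivative is at least~$d$.
This suffices.
Indeed, the derivative along such a block of length~$j$ is also at least $d^{-K'N_1} \la_0^j$, and hence at least $d^{1/2} \la^j$ for a suitable $\la \in (1, \la_0)$.
We cut off successive blocks until fewer than~$N_1$ units remain.

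Assume $N > N_1 + m + 1$ and consider only the first~$N_1$ units.
If one of them is longer than $(\log d)^2$ we are done, so suppose there is no such unit.
For $k \ge 1$, let~$Y_k$ be the pull-back of $B(x_k, \rho_1)$ by~$f^k$ that contains~$x_0$.
By~(R4), the sets $f^i(Y_k)$ with $i < k$ have diameter at most~$\rho_2$.
Call~$k$ \emph{marked} if it is the first time of a sojourn, or if no sojourn begins before time~$k$.

\partn{1}
We claim that for a marked~$k$ the degree of~$f^k$ on~$Y_k$ is at most $200^{m + 1}$.
Let $i < k$ be the least time, if any, such that $f^i(Y_k)$ contains a critical point~$c$.
The orbit of~$c$ follows that of~$x_i$ within~$\rho_2$ before time~$k$, and within~$\rho_1$ at time~$k$.

Suppose~$c$ is special.
Then~$i$ belongs to a sojourn in~$U_c$, so another sojourn begins at a time $k_1 \in (i, k]$; take the least one.
At time~$k_1$ the orbit of~$c$ is within~$3\rho_1$ of a critical point.
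This contradicts assertion~2 of Lemma~\ref{l:special}, because the first sojourn lasts while the orbit of~$c$ is in $B(c, \rho_1)$ and at most one step longer, and the two sojourns are at most~$N_1$ steps apart.

So~$c$ is ordinary.
We have $k - i \le N$, for otherwise at least $N - N_1 > m$ of the first~$N$ iterates of~$c$ would be within~$3\rho_1$ of~$\Crit$.
Hence at most $m + 1$ of the sets $f^j(Y_k)$ with $j < k$ contain a critical point.
The claim follows from~(R4).

\partn{2}
Let $k < k'$ be marked.
Then $f^k(Y_{k'})$ contains~$x_k$ and has diameter at most $\rho_2 = d^{-\beta} \rho_1$.
By part~1, the extremal distance between~$Y_{k'}$ and the complement of~$Y_k$ is at least an absolute multiple of $\log d$.
Extremal distances of nested sets are superadditive.
So there is an absolute $\sigma > 0$ such that, if~$k$ is the $(t + 1)$-st marked time, then $\diam Y_k \le d^{-\sigma t}$.

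Put $D = \max_{0 \le j \le k} |(f^j)'(x_0)|$.
By~\eqref{e:distortion}, the ball of center~$x_0$ and radius $d^{-K}/(k L_0^3 D)$ is contained in~$Y_k$.
Therefore
\begin{equation}\label{e:marked}
D \gtrsim d^{\sigma t - K - 3C_1}.
\end{equation}

\partn{3}
Suppose that after~$w$ units there is a run of $t + 2$ consecutive times that belong to no sojourn.
Apply~\eqref{e:marked} to the segment starting at the beginning of this run.
If $\sigma t > K'w + K + 3C_1 + 2$, we obtain the desired block.
If this never happens, then each such run has length at most $C(w + 1)$.
The number of sojourns among the first~$N_1$ units then tends to infinity with~$N_1$.
For large~$N_1$ the block is given directly by~\eqref{e:marked}.
\qed

\subsection{Admissible maps.}\label{ss:admissible}
Given a constant $C_2 \ge C_1$, put
$$
L = d^{C_2}, \quad r_* = 10^4 \log L, \quad \delta_* = e^{-r_*}, \quad \varphi(x) = \max \{ 0, \log (\delta_*/\delta(x)) \}.
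$$
For a critical point~$c$ put $v_n = f^{n + 1}(c)$ and $D_n = |(f^n)'(v_0)|$.
Given also $B \ge 100$ and $\la > 1$, put $\alpha = 1/(4B)$.
We say that a regular~$F$ is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)]
For all $x \in \CC$ and $n \ge 1$,
$$
\log |(f^n)'(x)| \ge n \log \la - B \Big( r_* + \sum_{j < n} \varphi(f^j(x)) \Big).
$$
\item[(A2)]
For each critical point~$c$ there is~$n_c$ such that
$$
\delta(v_k) \ge 1/L \ \text{ for } k \le n_c,
\qquad
D_{n_c} \ge e^{r_*/\alpha},
\qquad
\sum_{k \le n_c} D_k^{-1} \le L/2.
$$
\item[(A3)]
For each critical point~$c$, the partial derivative of~$v_{n_c}$ with respect to one of the $2d + 2$ standard coordinates of~$V_d^2$ has norm at least $2 D_{n_c}/L$.
\end{enumerate}

\begin{coro}\label{c:admissible}
There are $C_2$, $B$ and~$\la$ such that, for a sufficiently large~$N$, every~$F$ satisfying the conclusions of Proposition~\ref{p:first} is admissible.
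\end{coro}

\begin{proof}
Put $n_c = N - 1$ if~$c$ is ordinary, and $n_c = k + N - 1$ if~$c$ is special.
Then $\delta(v_j) \ge d^{-C_0}$ for $j \le n_c$.
Proposition~\ref{p:expansion} with $K = C_0$ bounds the sum in~(A2) by a power of~$d$ independent of~$N$.

For~(A3), put $j = 0$ in the ordinary case and $j = k + 1$ in the special case.
Let~$Z$ be the list of the points~$z_i$ with $0 \le i \le n_c$ and $i \neq j$.
Then $\Pi(z_j) \ge d^{-mC_0}$ and $D_j \le L_0^4$.
Take~$h$ as in Lemma~\ref{l:conditioning}, and perturb~$F$ in the direction of~$h$ times a unit vector of~$\C^2$ orthogonal to~$F(z_j)$.
To first order this moves~$f(z_j)$ with speed $\gtrsim \Pi(z_j)$, and it does not move the values of~$f$ on~$Z$.
The motion of~$c$ does not contribute, because $f'(c) = 0$.
So~$v_{n_c}$ moves with speed $\gtrsim \Pi(z_j) D_{n_c}/D_j$.
Some coordinate direction gives at least $(2d + 2)^{-1/2}$ times this speed.

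Now fix~$C_2$, independently of~$N$, so that~(A3) and the first and third inequalities of~(A2) hold.
To obtain~(A1), cut the orbit at the points where $\delta < \delta_*^2$, and apply Proposition~\ref{p:expansion} with $d^{-K} = \delta_*^2$ to the pieces.
At each cut point $\varphi \ge r_*$ and $\log |f'| \ge -3\varphi$, so~(A1) holds for suitable~$B$ and~$\la$.
Finally, Proposition~\ref{p:expansion} with $K = C_0$ gives $D_{n_c} \ge e^{r_*/\alpha}$ when~$N$ is large.
\end{proof}

\section{Parameter exclusion.}\label{s:exclusion}
Fix the constants of~\S\ref{ss:admissible}.
This section is devoted to the following proposition.

\begin{prop}\label{p:exclusion}
The event that~$F$ is admissible and $f \notin \CE_d$ is negligible.
\end{prop}

Throughout, $F$ is admissible.
For a critical point~$c$ put
$$
t_n = \log \max_{k \le n} D_k.
$$
We say that~$c$ \emph{fails} at time~$n$ if
$$
\sum_{k \le n} \varphi(v_k) > \alpha t_n.
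$$
By~(A2), this can only happen when $n > n_c$, and then $t_n \ge r_*/\alpha$.

Suppose~$c$ does not fail before time~$n$.
Apply~(A1) from time~$0$, and from a time at which the maximum defining~$t_n$ is attained.
We obtain
\begin{equation}\label{e:growth}
n \le C (t_n + r_*),
\qquad \text{and} \qquad
D_n \ge e^{t_n/2} \ \text{ if } n \ge n_c.
\end{equation}
In particular, if no critical point ever fails, then $f \in \CE_d$.
It also follows that
\begin{equation}\label{e:tail}
\sum_{n_c < k \le n} D_k^{-1} \le \delta_*,
\qquad
\sum_{k \le n} D_k^{-1} \le L.
\end{equation}

\subsection{Distortion sums.}
For $x \in \CC$ and $n \ge 0$ put
$$
Q(x, n) = \sum_{k < n} \frac{1}{\delta(f^k(x)) \, |(f^{n - k})'(f^k(x))|}.
$$
Then $|(f^n)'(x)| \ge 1/Q(x, n)$ for $n \ge 1$, and
\begin{equation}\label{e:cocycle}
Q(x, n + n') = \frac{Q(x, n)}{|(f^{n'})'(f^n(x))|} + Q(f^n(x), n').
\end{equation}

\begin{lemm}\label{l:entry}
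If an orbit segment satisfies $\delta(x_k) \ge \delta_*$ for $k < n$, and $\delta(x_n) < \delta_*$, then $Q(x_0, n) \le e^{r_*/10}$.
\end{lemm}

\begin{proof}
Put $B_j = B(x_n, (1 + 1/j)/(4L))$.
We show by induction on $j \le n$ that the pull-back of~$B_j$ by~$f^j$ to~$x_{n - j}$ is univalent.
By~(R4) all these pull-backs have diameter at most~$\rho_2$, so Koebe's theorem applies to them.
The case $j = 1$ holds because~$B_1$ contains no critical value, by~(A2).

Suppose the assertion holds for~$j$ but not for $j + 1$.
Let~$Y$ be the pull-back of~$B_{j + 1}$ by~$f^j$ to~$x_{n - j}$.
The distortion of~$f^j$ on~$Y$ is at most~$C j^8$, and the pull-back of~$Y$ to $x_{n - j - 1}$ contains a critical point~$c$.
The orbit of~$c$ satisfies $v_j \in B_{j + 1}$, so $j > n_c$.
Cauchy's estimate for the inverse branch of $f^{j - n_c}$ on~$B_j$ gives $D_j \ge D_{n_c}/(C L j^2)$.
Using also~(A1) at~$x_{n - j}$, we get
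$$
\diam Y \le C j^8 \min \{ L j^2 e^{-r_*/\alpha}, \, e^{B r_*} \la^{-j} \} \le \delta_*^3.
$$
Here the first bound serves for $j \le (\log d)^2$ and the second for larger~$j$.
By~(R2) it follows that $\delta(x_{n - j - 1}) < \delta_*$, a contradiction.

By Koebe's one quarter theorem each term of $Q(x_0, n)$ is at most~$CL$.
By~(A1) the terms with $n - k > (\log d)^2$ add up to at most~$1$.
So $Q(x_0, n) \le L^2$.
\end{proof}

\begin{lemm}\label{l:binding}
Let $c \in \Crit$ and $\dist(x, c) = e^{-r}$ with $r \ge r_*$.
Suppose~$c$ does not fail at any time~$k$ with $t_k \le 2r$.
Then there is an integer $b \ge 1$ such that
$$
|(f^b)'(x)| \ge e^{9r/10},
\qquad
Q(x, b) \le e^{r/10},
\qquad
\sum_{0 < k < b} \varphi(f^k(x)) \le r.
$$
\end{lemm}

\begin{proof}
Let~$n$ be the first time with $D_n \ge e^{39r/20}$, and put $b = n + 1$.
By~\eqref{e:growth} this time exists and $n \le Cr$.
Moreover $t_n = \log D_n \le 39r/20 + \log L \le 2r$.

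We have $\delta(v_k) \ge e^{-r/100}$ for $k \le n$.
For $k \le n_c$ this is given by~(A2).
For $k > n_c$ we have $r_* \le \alpha t_k$ and $\varphi(v_k) \le \alpha t_k$, so $\log (1/\delta(v_k)) \le 4 \alpha r \le r/100$.

Put $e_k = \dist(f^{k + 1}(x), v_k)$, so that $e_0 \le 2L e^{-2r}$.
By~\eqref{e:distortion} and induction, for $k \le n$,
$$
e_k \le 2 e_0 D_k \le 4 L^2 e^{-r/20},
\qquad
L^2 \sum_{j \le k} e_j/\delta(v_j) \le e^{-r/50}.
$$
So the derivatives along the two orbits agree within a factor of~$2$.
Hence $|(f^b)'(x)| \ge e^{19r/20}/(2L)$.
The first term of $Q(x, b)$ is at most $2L e^{r/20}$.
Each of the other~$n$ terms is at most $4 e^{r/100}$, because $D_k \le D_n$.
Finally, the sum of the values of~$\varphi$ is at most $\alpha t_n + 1 \le r$.
\end{proof}

\subsection{Essential returns.}
Suppose some critical point fails.
Among the first failures of the critical points choose one, say that of~$c$ at time~$n$, for which $t = t_n$ is least.

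\begin{lemm}\label{l:essential}
There are times $n_c < n_1 < \cdots < n_s \le n$ and integers $r_1, \ldots, r_s \ge r_* - 1$ such that
$$
\delta(v_{n_i}) \le e^{-r_i},
\qquad
Q(v_0, n_i) \le 2 e^{r_i/2},
\qquad
\alpha t/6 \le \sum r_i \le 3 \alpha t.
$$
\end{lemm}

\begin{proof}
A \emph{return} is a time $k \le n$ with $\delta(v_k) < \delta_*$.
Its \emph{depth} is
$$
\min \{ \log (1/\delta(v_k)), \, 2 \alpha t \}.
$$
For $k < n$ we have $\log (1/\delta(v_k)) \le r_* + \alpha t \le 2 \alpha t$.
So, by the minimality of~$t$, Lemma~\ref{l:binding} applies at every return before time~$n$.

Let~$k_1$ be the first return.
Given $k_i < n$, let~$b$ be the integer given by Lemma~\ref{l:binding} for~$v_{k_i}$, and let~$k_{i + 1}$ be the first return at or after $k_i + b$, if there is one.
Denote by~$h_i$ the depth of~$k_i$.
Either the last depth is~$2 \alpha t$, or the last inequality of Lemma~\ref{l:binding} gives $\sum_{k \le n} \varphi(v_k) \le 2 \sum h_i$.
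In both cases $\sum h_i \ge \alpha t/2$.

Define positive numbers by
$$
y_1 = r_*/10,
\qquad
y_{i + 1} = \max \{ y_i - \tfrac{7}{10} h_i, \, \tfrac{3}{10} h_i \}.
$$
By~\eqref{e:cocycle} and Lemmas~\ref{l:entry} and~\ref{l:binding},
$$
Q(v_0, k_{i + 1}) \le e^{r_*/10} \left( Q(v_0, k_i) e^{-9h_i/10} + e^{h_i/10} + 1 \right).
$$
So $\log Q(v_0, k_i) \le y_i$ for every~$i$.

Call~$k_i$ \emph{essential} if $y_i \le h_i/2$.
The first return is essential.
At an essential return $y_{i + 1} = \tfrac{3}{10} h_i$, and at any other one $y_{i + 1} \le y_i - \tfrac{1}{5} h_i$.
Thus the total depth of the other~$k_i$ is at most~$3/2$ times that of the essential ones.
The latter is therefore at least $\alpha t/5$.
Take essential returns in order until their total depth first reaches $\alpha t/5$, and let the~$r_i$ be the integer parts of their depths.
\end{proof}

\subsection{Parameter disks.}
Given a critical point~$c$, add a number $w \in \C$ to the coordinate of~$F$ given by~(A3).
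Denote by~$v_k(w)$ the continuation of~$v_k$, and by~$\delta_k(w)$ its distance to the critical set of the perturbed map.
For $n \ge 1$ put
$$
A_n = \sum_{k < n} D_k/\delta(v_k) = D_n Q(v_0, n),
\qquad
R_n = L^{-10}/A_n.
$$
The radii~$R_n$ decrease with~$n$.

\begin{lemm}\label{l:disk}
Suppose $n > n_c$ and that~$c$ does not fail before time~$n$.
\begin{enumerate}
\item[1.]
For $|w| \le R_n$ and $k < n$ we have $\delta_k(w) \le 2 \delta(v_k)$.
\item[2.]
For $\rho \le L^{-2}$, the set $\{ |w| \le R_n \mid \delta_n(w) \le \rho \}$ has diameter at most $C L^{11} Q(v_0, n) \rho R_n$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $|w| \le L^5 R_n$ and $e_k = \dist(v_k(w), v_k)$.
By~(R3) and~\eqref{e:distortion},
$$
e_0 \le 2L|w|,
\qquad
e_{k + 1} \le |f'(v_k)| \, e_k \left( 1 + L^2 e_k/\delta(v_k) \right) + L|w|.
$$
Since $4 L^4 |w| A_n \le 4/L$, induction and~\eqref{e:tail} give
\begin{equation}\label{e:shadowing}
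e_k \le 4 L^2 |w| D_k \quad \text{for } k \le n.
\end{equation}
Assertion~1 follows, because the critical points move by at most~$L|w|$ and $D_k \ge 1/L$.

By~(A3), (R3) and~\eqref{e:tail}, the derivative of~$v_n(w)$ at $w = 0$ has norm at least $D_n(2/L - L\delta_*) \ge D_n/L$.
As $D_n \le L A_n$, by~\eqref{e:shadowing} the point~$v_n(w)$ stays within $4 L^{-2}$ of~$v_n$.
So at most one critical point~$c'(w)$ can come within~$\rho$ of it.

Rotate~$v_n$ to~$0$.
By~\eqref{e:shadowing} and Cauchy's estimate, on $\{ |w| \le R_n \}$ the derivative of~$v_n(w)$ varies by at most $C L^{-3} D_n$.
That of~$c'(w)$ is at most~$2L$, which is much smaller than $D_n/L$ by~\eqref{e:growth}.
Therefore $w \mapsto v_n(w) - c'(w)$ multiplies distances on this disk by at least $D_n/(2L)$.
Assertion~2 follows from $1/D_n = L^{10} Q(v_0, n) R_n$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:exclusion}.}
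To each admissible~$F$ with $f \notin \CE_d$ associate the critical point~$c$ of Lemma~\ref{l:essential}, the coordinate given for~$c$ by~(A3), the integer $\tau = \lfloor t \rfloor$, and the \emph{pattern} $(n_i, r_i)_{i \le s}$.

\partn{1}
For a given~$\tau$ we have $n_s \le C\tau$ by~\eqref{e:growth}, and also $\sum r_i \le C\tau$ and $s \le C\tau/r_*$.
So a pattern is determined by two subsets of $\{ 1, \ldots, \lfloor C\tau \rfloor \}$ with at most $C\tau/r_*$ elements.
Since $r_* \to \infty$ with~$d$, there are at most $e^{\alpha \tau/24}$ patterns.

\partn{2}
Fix a coordinate and a complex line in~$V_d^2$ parallel to its axis, and tile this line with squares of side~$L^{-2}$.
Let~$\Delta$ be a square containing an admissible parameter.
By~(R3) the critical points can be labeled holomorphically on the square with the same center and twice the side.
By~(R1) the norm of an admissible parameter is at most~$d$, so the Gaussian density varies by a bounded factor on~$\Delta$.

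Fix a label~$c$, an integer~$\tau$ and a pattern.
Let~$X$ be the set of admissible parameters in~$\Delta$ with these data.
Let~$E_i$ be the union, over $F \in X$, of the disks in the line with center~$F$ and radius $R_{n_i}(F)$.
Let~$E_i'$ be the subset of~$E_i$ on which~$v_{n_i}$ is within $2 e^{-r_i}$ of the critical set.
By assertion~1 of Lemma~\ref{l:disk} we have $E_{i + 1} \subset E_i'$, and clearly $X \subset E_s'$.
By assertion~2, the set~$E_i'$ occupies a proportion at most $C L^{22} e^{-r_i}$ of each of the disks forming~$E_i$.
Choosing disjoint disks whose dilates cover~$E_i$ requires the same estimate on the dilates; the proof of Lemma~\ref{l:disk} gives it with~$R_n$ replaced by~$5R_n$, without change.
So Vitali's covering lemma yields
$$
\Area(E_i') \le C L^{22} e^{-r_i} \Area(E_i) \le e^{-r_i/2} \Area(E_i).
$$
Hence $\Area(X) \le 4 e^{-\alpha \tau/12} \Area(\Delta)$.

\partn{3}
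Sum over the patterns, over $\tau \ge r_*/\alpha - 1$ and over the $2d - 2$ labels.
Then apply Fubini's theorem and sum over the $2d + 2$ coordinates.
The probability in question is at most
$$
C d^2 \sum_{\tau \ge r_*/\alpha - 1} e^{-\alpha \tau/24} \le C d^2 e^{-r_*/24}.
$$
This is negligible, because $r_* \ge 10^4 \log d$.
\qed

\section{Proof of Theorem~\ref{t:main}.}\label{s:proof}

\subsection{The upper bound.}
By Proposition~\ref{p:first}, Corollary~\ref{c:admissible} and Proposition~\ref{p:exclusion}, for every $\e > 0$ we have
$$
\limsup_{d \to \infty} d \, (1 - \nu_d(\CE_d)) \le 8 \Area(M_\e)/\pi.
$$
As~$M$ is compact, $\Area(M_\e) \to \Area(M)$ when $\e \to 0$.
This proves the last inequality of the theorem.
The middle one holds because a map in~$\CE_d$ has no attracting cycle.

\subsection{The lower bound.}
Let~$H'$ be a compact subset of~$H$.
Call a critical point \emph{trapped} if~(R1) holds, $\omega \ge 2 d^{-\gamma}$ and $\kappa \in H'$.
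Attracting cycles persist under perturbation.
So, by~\eqref{e:model} and compactness, for large~$d$ a map with a trapped critical point has an attracting cycle.

When $|\Lambda| \to \infty$ and $E = H'$, the inequality in~\eqref{e:kappa} is an asymptotic equality.
Together with~\eqref{e:small core} and the last assertion of Lemma~\ref{l:regular}, this gives
\begin{equation}\label{e:trapped}
(2d - 2) \, \PP^* \{ c \text{ is trapped} \} = \frac{8 \Area(H') + o(1)}{\pi d}.
\end{equation}
The probability that there is exactly one trapped critical point is equal to
$$
(2d - 2) \, \PP^* \{ c \text{ is the only trapped critical point} \}.
$$
It remains to show that a second one is unlikely.

Observe~$F$ three times at~$c$, which determines~$\omega$ and~$\kappa$.
If~$c$ and $c' \neq c$ are both trapped, then
$$
\dist(c, c') \gtrsim \ell d^{-\gamma},
\qquad
\| F(c') \| \ge d^{-\gamma},
\qquad
\dist(f(c'), c') \lesssim \ell^2 d^{\gamma}.
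$$
Fix a net of mesh~$\ell^2$, with $O(d^2)$ points.
The point~$x$ of the net closest to~$c'$ satisfies
$$
\Pi(x) \gtrsim d^{-3\gamma},
\quad
\| F(x) \| \gtrsim d^{-\gamma},
\quad
\dist(f(x), x) \lesssim \ell^2 d^{\gamma},
\quad
|W(x)| \lesssim \ell.
$$
By Lemma~\ref{l:conditioning}, for a given~$x$ this has conditional probability $\lesssim \ell^6 d^{16\gamma}$.
So the conditional probability of a second trapped critical point is $\lesssim d^{-1 + 16\gamma} = o(1)$.

Thus the probability of having an attracting cycle is at least the right hand side of~\eqref{e:trapped}.
Letting~$H'$ exhaust~$H$ completes the proof of Theorem~\ref{t:main}.
\qed

\end{document}
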